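# An example of a fast quantum walk whose classical cost is linear in the size of the graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** This note constructs unweighted graphs of bounded degree, with at most $N$ vertices, on which a continuous-time quantum walk moves from one vertex to another in time polylogarithmic in $N$, with probability arbitrarily close to one. Any classical algorithm that makes $q$ queries finds the second vertex with probability $O(q/N)$. The classical cost is therefore $\Theta(N)$, the largest possible, whereas for welded trees it is about $\sqrt N$. The method also gives a partial Boolean function on $N$ bits that needs $\Omega(N)$ randomized queries but only $O(\log N\log\log N)$ quantum queries.

---

**Introduction.** Childs, Farhi, and Gutmann [1] showed that a quantum walk crosses a pair of glued binary trees exponentially faster than a classical random walk. With a random weld between the trees, the advantage holds against every classical algorithm [2,3]. Later work made the quantum traversal faster [4,5] and deterministic [6], and extended it to other hierarchical graphs [7]. The classical cost of crossing welded trees with $N$ vertices, however, is only $\tilde\Theta(\sqrt N)$ (see [8]).

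The largest known separations for Boolean functions come from $k$-fold Forrelation and its variants [9–12]. At bounded error, they separate $2^{O(k)}$ quantum queries from about $N^{1-1/k}$ randomized queries. When the quantum cost is polylogarithmic, this gives a classical lower bound of $N^{1-\Theta(1/\log\log N)}$. To our knowledge, a bound of $N/\mathrm{polylog}\,N$ was not known in this regime, either for graphs or for functions.

Here we obtain $\Omega(N)$ in both settings. The main step is to show that a certain random circuit of phases mixes on the unit sphere even when a constant fraction of its phases are fixed arbitrarily. This allows us to plant any desired output in the circuit without classical detection. We then convert the circuit into a graph.

**Random walks.** The quantum walk on a graph is the evolution $e^{-iHt}$ in a Hilbert space with one basis state for each vertex. As in [2], we take $H$ to be the adjacency matrix. The Laplacian used in [1] is treated in the discussion.

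We compare this walk with all classical ways of exploring the graph, in the model of [2]. The vertices have distinct, uniformly random names of $3\lceil\log N\rceil$ bits. A query submits a string and receives the sorted names of its neighbors, or a rejection if the string names no vertex. The algorithm is given the name of a vertex $\mathrm{in}$ and must output the name of a vertex $\mathrm{out}$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every $\epsilon\in(0,1)$ there are an integer $d=O(1/\epsilon)$ and, for infinitely many $N$, a time $T\le(\log N)^C$ and a distribution on connected simple graphs with at most $N$ vertices, such that:*

*(a) two vertices have degree $d+1$, and all others have degree at most $3$;*

*(b) on every graph of the distribution, $|\langle\mathrm{out}|e^{-iHT}|\mathrm{in}\rangle|^2\ge1-\epsilon$;*

*(c) every classical algorithm making $q\ge1$ queries succeeds with probability at most $Cq/N$.*

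The vertex $\mathrm{out}$ is recognizable from its neighborhood, so exhaustive search finds it with $N$ queries. A quantum computer finds it with $\mathrm{polylog}\,N$ queries by simulating the walk [13].

**An example.** Let $n$ be a sufficiently large power of two. Logarithms are to base two, $P_S$ projects onto the coordinates in $S$, and $F$ is the normalized $n\times n$ Hadamard matrix. Let $B$ be the power of two in $[\log^6n,\,2\log^6n)$. We use three published facts.

1. There is an absolute constant $\kappa\in(0,1]$ and an orthogonal decomposition $\mathbb R^B=E\oplus E^\perp$ such that $\|w\|_1\ge\kappa\sqrt B\,\|w\|$ for all $w\in E\cup E^\perp$ [14].
2. There is a $B$-regular bipartite multigraph with $n/B$ vertices on each side whose biadjacency matrix has second singular value at most $2\sqrt B$ [15].
3. There is a set $\Omega$ such that $\big|2\|P_\Omega Fy\|^2-\|y\|^2\big|\le\|y\|^2/4$ for all $y\in\mathbb C^n$ with at most $n/\log^5n$ nonzero entries. This is the restricted isometry theorem of [16], applied to a random half of the rows of $F$.

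Let $Q=\Pi_E+e^{i/10}\Pi_{E^\perp}$, where $\Pi_E$ and $\Pi_{E^\perp}$ are the orthogonal projections. This is a unitary on $\mathbb C^B$ with $\|Q-I\|\le1/10$.

Identify the $n$ coordinates with the edges of the multigraph. Its left vertices partition the coordinates into blocks of size $B$, and so do its right vertices. Let $Q_L$ apply $Q$ to every left block, and let $Q_R$ apply $Q$ to every right block. Finally, let $U=F(2P_\Omega-I)F$. This matrix is Hermitian and unitary, and the third fact gives

$$\|P_SUP_S\|\le1/4\qquad\text{whenever }|S|\le n/\log^5n.\tag{1}$$

A *round* is a product $V_{10}D_{10}\cdots V_1D_1$, where each *layer* $D_l$ is a diagonal matrix of $n$ phases and

$$(V_1,\dots,V_{10})=(Q_L,\,Q_R,\,Q_L,\,U,\,Q_L,\,Q_R,\,Q_L,\,I,\,F,\,I).$$

Let $W$ and $W'$ each be a product of $r=\lceil C_0\log n\rceil$ rounds, with separate phases in every layer. There are $20rn$ phases in all. The next section proves the following statement.

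**Proposition 2.** *There are absolute constants $\delta,C_0>0$ such that, for all unit vectors $x,x'\in\mathbb C^n$, some distribution on the phases has these two properties.*

*(i) Always $\|W'^\dagger Wx-x'\|\le3/\sqrt n$.*

*(ii) For any classical algorithm that adaptively reads at most $\delta rn/2$ phases, the acceptance probability is within $6/n^2$ of its value for independent uniform phases.*

*Linear maps as graphs.* We represent linear equations by zero-energy states of a bipartite graph, as is done in formula evaluation and span programs [17].

A *gadget* is a bipartite graph whose vertices are *variables* and *constraints*. Each constraint says that the values on its neighbors sum to zero. Some variables are inputs $x$, and we write $z$ for the rest, so the constraints read $M_0x+M_1z=0$. We require $M_1$ to be square and invertible. The outputs are selected entries $\Pi z$, and they equal $\Gamma x$, where $\Gamma=-\Pi M_1^{-1}M_0$.

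Given numbers $\lambda$ on the outputs, the *dual solution* is the assignment $\phi$ to the constraints with $M_1^{\mathsf T}\phi=-\Pi^{\mathsf T}\lambda$. The sums of $\phi$ around the inputs are then

$$M_0^{\mathsf T}\phi=\Gamma^{\mathsf T}\lambda.\tag{2}$$

We use four basic gadgets.

| Gadget | Constraints | Output |
|---|---|---|
| negate | $x+y=0$ | $y=-x$ |
| add | $x+x'+y=0$ | $y=-x-x'$ |
| copy | $x+u=u+y=u+y'=0$ | $y=y'=x$ |
| halve | $x+u+v=u+w=v+w=w+y=0$ | $y=-x/2$ |

Their inputs and outputs have degree one. Identifying outputs with inputs in an acyclic pattern therefore gives a gadget of maximum degree $3$, since the new $M_1$ is block triangular. Solutions propagate forward through the maps $\Gamma$. By (2), dual solutions propagate backward through their transposes.

Consider a real matrix with at most $2B$ rows and columns, whose entries are multiples of $2^{-p}$ in $[-1,1]$. To compute it, halve each input $p$ times, make the required number of copies, negate where necessary, and add. A zero row is computed as $x-x$. This gadget has $\mathrm{poly}(B,2^p)$ vertices and $\mathrm{poly}(B,2^p)$ directed paths through its basic gadgets. Its solution and dual solution thus have norms at most $\mathrm{poly}(B,2^p)$ times $\|x\|$ and $\|\lambda\|$, respectively.

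*The graph.* Regard $\mathbb C^n$ as $\mathbb R^{2n}$, and let $x_0=(1,\dots,1)/\sqrt{2n}\in\mathbb R^{2n}$. The map $\alpha\mapsto\alpha W'^\dagger Wx_0$ is a product of $O(\log^2n)$ isometries, which we call *stages*. Each stage is a direct sum of matrices with at most $2B$ rows and columns. Indeed, $x_0$ is produced by $\log(2n)$ stages of splittings $\alpha\mapsto(\alpha,\alpha)/\sqrt2$, the matrix $F$ is a product of $\log n$ stages of $2\times2$ blocks, and each phase is a $2\times2$ rotation.

Round all entries to multiples of $2^{-p}$, where $p=\lceil9\log\log n\rceil$. Each stage changes by at most $2B\,2^{-p}$ in norm, so every partial product changes by $O(1/\log n)$. Replace each matrix by its gadget. For all values of the phases, the result has at most $nL$ vertices, where $L$ is an integer bounded by a fixed power of $\log n$.

Next we insert long paths. On each of the two inputs and two outputs of every phase gadget, insert a separate *lead* of $2L$ negations. To each of the $n$ final outputs that carries a real part, append a *tail* of $2rL$ negations. These paths compute the identity. Call the resulting gadget the *core*.

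Every partial product of stages has norm at most $2$. Hence the solution and dual solution of the core have norms at most $\Lambda|\alpha|$ and $\Lambda\|\lambda\|$, for some $\Lambda=\mathrm{polylog}\,n$ independent of the phases. Put $s=\lceil\log(\Lambda\log n)\rceil$.

One more gadget is needed. For $d\ge3$, a *funnel* has the constraints

$$x+u_1+\dots+u_d=0,\qquad u_j+w_j=0\ \ (j\le d),\qquad w_j+u_{j+1}=0\ \ (j<d).$$

Its output is $w_d=x/d$. The first constraint is called the *hub*. All $2d$ variables other than $x$ have modulus $|x|/d$, and every entry of the dual solution has modulus at most $|\lambda|$.

Choose $m\in\{1,\dots,n\}$ uniformly, and draw the phases from Proposition 2 with $x=x_0$ and $x'=e_m$. The graph $G$ consists of the following pieces, in series:

1. a funnel, whose input is the vertex $\mathrm{in}$;
2. $s$ halvings;
3. the core;
4. $s$ halvings, attached to the end of tail $m$;
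5. a second funnel with the roles of variables and constraints exchanged. Its vertex $w_d$, now a constraint, is joined by an edge to the output of the last halving. Its vertex $x$, also a constraint, is the vertex $\mathrm{out}$.

With $\mathrm{out}$ omitted, the last piece is a gadget whose output is its hub. Its matrix $M_1$ is the transpose of that of a funnel. It therefore multiplies by $1/d$, and its solutions and dual solutions are those of a funnel, interchanged.

The graph is connected and satisfies (a). The vertices $\mathrm{in}$ and $\mathrm{out}$ are the only vertices of degree one adjacent to a hub. The leads contribute $320rnL$ vertices and the tails $4rnL$, so for large $n$ the total is at most

$$N=400\,rnL=n\,\mathrm{polylog}\,n.$$

*The classical case.* Count the algorithm's answer as one more query, and put $q'=q+1$. We may assume $q'\le\delta rnL/2$, since otherwise (c) is trivial for $C\ge1600/\delta$.

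Modify the oracle so that it rejects every name not yet disclosed to the algorithm. The undisclosed names are uniform among the unused strings, so this changes the run with probability $O(q/N^2)$. The vertices successfully queried now form a connected set containing $\mathrm{in}$.

Let $G^\circ$ consist of the first three pieces of $G$. This graph is determined by the phases alone. The runs on $G$ and $G^\circ$ agree until the end of tail $m$ is queried, and the algorithm cannot succeed without querying that vertex.

A run on $G^\circ$ can be simulated by inventing names as they are needed, and reading a phase only when a vertex of its gadget is first queried. Before such a query, the algorithm must have queried the whole interior of one of that gadget's leads. The simulation therefore reads at most $q'/L\le\delta rn/2$ phases. For the same reason, it reaches the ends of at most $q'/(rL)$ tails.

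By Proposition 2(ii), the probability of reaching the end of tail $m$ is within $6/n^2$ of its value for uniform phases. With uniform phases, the run does not depend on $m$. Averaging over $m$ bounds the success probability by

$$\frac{q'}{rnL}+\frac6{n^2}+O\!\left(\frac q{N^2}\right)=O\!\left(\frac qN\right).$$

This proves (c).

*The quantum case.* We use weak coupling at the two ends to produce a two-level oscillation, an idea familiar from spin chains [18].

Let $\psi$ be the solution with value $1$ at $\mathrm{in}$, extended by zero on the constraints. Let $\phi$ be the dual solution with $\lambda=1$ at the final hub and $\lambda=0$ at all unused outputs. Extend $\phi$ by $1$ at $\mathrm{out}$ and by zero on the variables.

The vector $\psi$ satisfies every constraint except $\mathrm{out}$, and $\phi$ sums to zero around every variable except $\mathrm{in}$. If $\mu$ is the value of $\psi$ at the final hub, then (2) gives

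$$H\psi=\mu\,|\mathrm{out}\rangle,\qquad H\phi=\mu\,|\mathrm{in}\rangle.\tag{3}$$

By Proposition 2(i) and the rounding estimate,

$$\mu=d^{-2}4^{-s}\big(1+O(1/\log n)\big).$$

Next we bound the squared norm of $\psi-|\mathrm{in}\rangle$. The first funnel contributes $2/d$, and the first chain of halvings contributes a geometric sum of size $O(1/d^2)$. The core contributes at most $(\Lambda2^{-s}/d)^2=o(1)$, and the remaining pieces contribute $o(1)$. The same estimates, read in the opposite direction, apply to $\phi-|\mathrm{out}\rangle$. Thus

$$\rho:=\max\big(\|\psi-|\mathrm{in}\rangle\|,\ \|\phi-|\mathrm{out}\rangle\|\big)=O(d^{-1/2}).$$

Set $\chi(t)=\cos(\mu t)\,\psi-i\sin(\mu t)\,\phi$. From (3),

$$i\dot\chi-H\chi=\mu\cos(\mu t)\big(\phi-|\mathrm{out}\rangle\big)-i\mu\sin(\mu t)\big(\psi-|\mathrm{in}\rangle\big).$$

The two terms have disjoint supports, so the right side has norm at most $\mu\rho$. Integrating gives $\|e^{-iHt}\psi-\chi(t)\|\le\mu t\rho$.

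Take $T=\frac\pi2d^24^s$, which is polylogarithmic in $N$. Then $\mu T=\pi/2+O(1/\log n)$, so

$$\big\|e^{-iHT}|\mathrm{in}\rangle+i|\mathrm{out}\rangle\big\|=O(d^{-1/2})+O(1/\log n).$$

For large $n$, the probability of being anywhere other than $\mathrm{out}$ is therefore $O(1/d)$. This proves (b).

**The limiting distribution.** It remains to prove Proposition 2. Suppose that some phases of $W$ are *fixed* to arbitrary values, while the others are *free*, meaning independent and uniform. We will show that $Wx$ is still close to uniform on the sphere.

The first lemma says that no vector can remain concentrated on a small set of coordinates throughout a round. Its use of an expander with Euclidean sections on the blocks follows [19].

**Lemma 3.** *There are absolute constants $a,\delta_0\in(0,1)$ with the following property. Let $y_1$ be a unit vector, and let $y_{l+1}=V_lD_ly_l$ with arbitrary phases. If $|S|\le\delta_0n$, then $\|P_{S^c}y_l\|\ge a$ for some $l\le8$.*

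*Proof.* Put $\beta=\kappa^2/4$ and $\delta_0=\beta^2/2$. Let $J$ be a set of at most $\beta B$ coordinates in one block. For $w\in E\cup E^\perp$,

$$\kappa\sqrt B\,\|w\|\le\|w\|_1\le\tfrac\kappa2\sqrt B\,\|w\|+\sqrt B\,\|P_{J^c}w\|,$$

so $\|w\|\le(2/\kappa)\|P_{J^c}w\|$. Taking real and imaginary parts extends this to the complex spans of $E$ and $E^\perp$.

For any $z\in\mathbb C^B$, the vectors $\Pi_Ez$ and $\Pi_{E^\perp}z$ are linear combinations of $z$ and $Qz$ with bounded coefficients. Hence there is an absolute constant $C_1$ such that

$$\|z\|^2=\|Qz\|^2\le\tfrac12C_1^2\big(\|P_{J^c}z\|^2+\|P_{J^c}Qz\|^2\big).\tag{4}$$

Suppose that $\|P_{S^c}y_l\|<a$ for all $l\le8$. Let $X$ be the union of the left blocks that contain more than $\beta B$ elements of $S$. Then $|X|\le\beta n/2$. Sum (4) over the other left blocks, at steps $1,3,5,7$. Since phases do not change moduli, this gives $\|P_{X^c}y_l\|\le C_1a$ for all $l\le8$.

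Let $Y$ be the union of the right blocks that contain more than $\beta B$ elements of $X$. The same argument at steps $2$ and $6$ gives

$$\|P_{Y^c}y_3\|\le C_1^2a,\qquad\|P_{Y^c}y_6\|\le C_1^2a.$$

On average, a right block contains at most $\beta B/2$ elements of $X$. By the singular value bound, the squared deviations from this average sum to at most $4B\cdot(n/B)=4n$. So $Y$ consists of at most $16n/(\beta B)^2$ blocks, and $|Y|\le16n/(\beta^2B)\le n/\log^5n$.

Since $\|Q_L-I\|\le1/10$, both $y_4$ and $y_5$ have norm at most $1/10+C_1^2a$ outside $Y$. But $y_5=UD_4y_4$, so (1) gives

$$1\le\|P_{Y^c}y_5\|+\|P_YUP_Y\|+\|P_{Y^c}y_4\|\le\tfrac14+\tfrac15+2C_1^2a.$$

This is false if $a$ is small enough. ∎

Fix a power of two $\delta\le\delta_0/32$, and put $h=\delta n$. Call a round *good* if at most $h$ of its phases are fixed. For a good round, let $Z=V_8D_8\cdots V_1D_1$, and let $P$ project onto the coordinates that are free in layer $9$.

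**Lemma 4.** *Let $b=a\sqrt\delta/4$. For any subspace of complex dimension at most two, with probability $1-O(1/n)$ every $y$ in the subspace satisfies $\|PZy\|\ge b\|y\|$.*

*Proof.* First fix a unit vector $y=y_1$. For each $l\le8$, order the free coordinates of layer $l$ by decreasing $|y_l(j)|$, breaking ties by index. Let $S_l$ consist of the fixed coordinates of that layer and the first $3h$ free ones. Let $J_l$ consist of the free coordinates in positions $h+1,\dots,3h$.

The union of the $S_l$ has at most $32h\le\delta_0n$ elements. By Lemma 3, at least one of the events $\mathcal A_l=\{\|P_{S_l^c}y_l\|\ge a\}$ occurs. On $\mathcal A_l$,

$$a^2/n\le|y_l(j)|^2\le1/h\qquad(j\in J_l).$$

Both $\mathcal A_l$ and $J_l$ are determined by the layers before $l$. Condition on all phases except the phases $\omega_j$, $j\in J_l$, of layer $l$, and suppose that $\mathcal A_l$ holds. Then

$$PZy=v+\sum_{j\in J_l}\omega_jv_j,\qquad v_j=y_l(j)\,PRe_j,$$

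where $R$ is a fixed unitary and $\|v\|\le1$. Since $I-P$ has rank at most $h$, we have $\sum_j\|PRe_j\|^2\ge2h-h=h$. The mean of $\|PZy\|^2$ is therefore at least $a^2\delta$.

Bessel's inequality gives $\sum_j|\langle w,v_j\rangle|^2\le\|w\|^2/h$ for every $w$. Also $\sum_j\|v_j\|^2\le1$. So the variance of $\|PZy\|^2$ is

$$2\sum_j|\langle v,v_j\rangle|^2+\sum_{j\ne k}|\langle v_j,v_k\rangle|^2\le3/h.$$

Chebyshev's inequality and a union bound over $l$ show that $\|PZy\|\ge2b$ except with probability $O(1/n)$. To finish, apply this to a $b$-net of the unit sphere of the subspace, which has bounded size. ∎

We now couple two copies of the circuit by aligning their phases. Couplings of this kind are used for Kac's walk [20] and its parallel versions [21]. The difference here is the presence of fixed phases.

**Lemma 5.** *There is an absolute constant $c>0$ with the following property. Let $x,x'$ be unit vectors with $\mathrm{Re}\langle x,x'\rangle\ge0$. Two copies of a good round, applied to $x$ and $x'$, can be coupled so that the distance between the vectors never increases, and its square is multiplied in expectation by at most $1-c$.*

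*Proof.* Using identical phases in a layer preserves the distance.

Alternatively, if the vectors entering a layer are $u$ and $u'$, we may *align* them. At each free coordinate $j$, the first copy uses $\omega_j$ and the second uses $\omega_je^{i\alpha_j}$, where $\alpha_j=\arg u_j-\arg u'_j$ (take $\alpha_j=0$ if either entry vanishes). Given the past, both sets of free phases are independent and uniform.

Define the Hermitian matrix $K=(u'u^\dagger-uu'^\dagger)/2i$, so that $|K_{jj}|=|u_j||u'_j||\sin\alpha_j|$. Alignment lowers the squared distance by

$$\sum_{j\text{ free}}2|u_j||u'_j|(1-\cos\alpha_j)\ \ge\sum_{j\text{ free}}|u_j||u'_j|\sin^2\alpha_j\ \ge\Big(\sum_{j\text{ free}}|K_{jj}|\Big)^2.\tag{5}$$

The last step is the Cauchy–Schwarz inequality, with $\sum_j|u_j||u'_j|\le1$.

Use identical phases in layers $1$ through $8$, and form $K$ from $u=Zx$ and $u'=Zx'$. Its Hilbert–Schmidt norm satisfies

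$$\|K\|_{\rm HS}^2=\tfrac12\big(1-\mathrm{Re}(\langle x,x'\rangle^2)\big)\ge\tfrac12\big(1-\mathrm{Re}\langle x,x'\rangle\big)=\tfrac14\|x-x'\|^2.$$

The range of $K$ lies in the span of $u$ and $u'$. By Lemma 4, with probability at least $1/2$,

$$\Delta:=\|PKP\|_{\rm HS}\ge b\|KP\|_{\rm HS}=b\|PK\|_{\rm HS}\ge b^2\|K\|_{\rm HS}\ge\tfrac12b^2\|x-x'\|.\tag{6}$$

If the diagonal of $PKP$ carries at least half of $\Delta^2$, align in layer $9$ and use identical phases in layer $10$. By (5), the squared distance falls by at least $\Delta^2/2$.

Otherwise, use identical phases $\omega_j$ in layer $9$ and align in layer $10$. The matrix in (5) is then $K'=FD_9KD_9^\dagger F$. Write each free phase as $\omega_j=\varepsilon_j\omega'_j$, with independent uniform signs $\varepsilon_j$ and phases $\omega'_j$. Given $\omega'$, each entry $K'_{gg}$ is a real polynomial of degree at most two in the signs. For free $j<k$, the coefficient of $\varepsilon_j\varepsilon_k$ is

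$$\pm\tfrac2n\,\mathrm{Re}\big(\omega'_j\,\overline{\omega'_k}\,K_{jk}\big).$$

Bonami's inequality [22] states that such a polynomial $f$ satisfies $\|f\|_4\le3\|f\|_2$. Hölder's inequality then gives $\mathbb E|f|\ge\|f\|_2/9$. Now average over $\omega'$, using convexity of the Euclidean norm and the mean value $2/\pi$ of $|\cos|$. This yields

$$\mathbb E|K'_{gg}|\ge\frac4{9\pi n}\Big(\sum_{j<k\text{ free}}|K_{jk}|^2\Big)^{1/2}\ge\frac\Delta{15n}.$$

At least $n/2$ coordinates $g$ are free in layer $10$. By (5) and Jensen's inequality, the squared distance falls in expectation by at least $(\Delta/30)^2$.

Combining the two cases with (6) proves the lemma, with $c=b^4/7200$. ∎

*Proof of Proposition 2.* Let $\sigma$ be an assignment of values to at most $hr/2=\delta rn/2$ phases of $W$. At least half of the rounds are good. Apply Lemma 5 in those rounds, and use identical phases in the others. Two unit vectors at distance at most $\sqrt2$ then end at expected distance at most $\sqrt2(1-c)^{r/4}$.

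Any two unit vectors are within $\sqrt2$ of a common third one. Their output distributions are thus within $2\sqrt2(1-c)^{r/4}$ in the Wasserstein distance, which is the least expected Euclidean distance over all couplings. For large $C_0$, this is at most $n^{-4}$. A uniformly random input gives a uniformly random output, whatever the phases are. Hence, for every $x$ and every such $\sigma$, the distribution of $Wx$ is within Wasserstein distance $n^{-4}$ of the uniform distribution on the sphere.

Now add independent noise, uniform on the cube $[-1/n,1/n]^{2n}$, and let $\nu$ be its density. A shift by $v$ changes the noise distribution by at most $n\|v\|_1/2\le n^2\|v\|$ in total variation.

Write $f_\sigma$ for the density of $Wx$ plus noise, given $\sigma$. Write $f'_{\sigma'}$ for the density of $W'x'$ plus noise, given a similar assignment $\sigma'$. Let $f$ and $f'$ correspond to the empty assignments. All these densities are within $\eta=n^{-2}$, in total variation, of the density of a uniform unit vector plus noise. Any two of them are therefore within $2\eta$.

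Put $g=\min(f,f')$, so that $1-2\eta\le\int g\le1$. Give the phases the following density relative to the uniform distribution:

$$\frac1{\int g}\int_{g>0}g(z)\,\frac{\nu(z-Wx)}{f(z)}\,\frac{\nu(z-W'x')}{f'(z)}\,dz.\tag{7}$$

Averaging over the phases shows that (7) is normalized. It vanishes unless $Wx$ and $W'x'$ are both within $\sqrt{2/n}$ of a common point. This gives (i).

For (ii), we bound the probability of every transcript from below, as in Patarin's method [23]. For nonnegative $\xi,\xi'$ we have $\xi\xi'\ge1-(1-\xi)_+-(1-\xi')_+$. So the marginal density of (7) at any assignment $(\sigma,\sigma')$ to at most $\delta rn/2$ phases is

$$\frac1{\int g}\int_{g>0}g\,\frac{f_\sigma}f\,\frac{f'_{\sigma'}}{f'}\ \ge\ \int g-\int(f-f_\sigma)_+-\int(f'-f'_{\sigma'})_+\ \ge\ 1-6\eta.$$

Fix the algorithm's coins. Its transcript is an assignment of this kind, and it produces that transcript exactly when the phases agree with the assignment. The marginal above is therefore the density of the transcript under (7), relative to its distribution under uniform phases. Since this density is everywhere at least $1-6\eta$, the two distributions are within $6\eta$ in total variation. ∎

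This completes the proof of Theorem 1.

**Boolean functions.** The same circuit gives separations for queries to single bits. Let $\mathrm Q$ and $\mathrm R$ denote bounded-error quantum and randomized query complexity.

**Theorem 6.** *For infinitely many $N$, there is a partial Boolean function on $N$ bits with*

$$\mathrm Q=O(\log N\log\log N)\quad\text{and}\quad\mathrm R=\Omega(N).$$

*There is also such a family with $\mathrm Q=O(\log N)$ and $\mathrm R=\Omega(N/\log\log N)$.*

*Proof.* Truncate the angle of each phase occurring in $W'^\dagger W$ to $k=\lceil\log(400\pi r)\rceil=O(\log\log n)$ bits. This changes the product by at most $1/10$ in norm. The problem is to find the sign of $\mathrm{Re}\langle x_0,W'^\dagger Wx_0\rangle$ for the truncated circuit, promised that its modulus is at least $4/5$.

A Hadamard test uses each of the $20r$ layers once and answers correctly with probability at least $9/10$. On the other hand, Proposition 2 with $x=x_0$ and $x'=\pm x_0$ gives distributions supported on the two sides of the promise. An algorithm reading at most $\delta rn/2$ phases distinguishes them with advantage at most $12/n^2$.

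For the first statement, store the angles by coset coding [24]. By the Gilbert–Varshamov bound, there is a $k\times10k$ binary matrix $A$ of rank $k$ whose row space has minimum distance greater than $k$. Let a word $w\in\mathbb F_2^{10k}$ represent the angle $Aw$, so that $N=200krn$. A quantum algorithm implements a layer with $20k$ queries, which gives $\mathrm Q=O(rk)$.

For the lower bound, represent each angle by a uniformly random word. No nonzero vector in the row space is supported on $k$ coordinates, so any $k$ bits of the word are uniform and independent of the angle. A simulator can answer the first $k$ distinct queries to each word at random, and read the phase only if a further query arrives. Thus $q$ queries read at most $q/k$ phases, and $\mathrm R\ge k\delta rn/2=\Omega(N)$.

For the second statement, store the angles in plain binary. Then $N=20krn$ and $\mathrm R\ge\delta rn/2$. The $j$th bit of an angle contributes $2\pi2^{-j}$, so a layer costs total time at most $2\pi$ in the continuous-time query model. Bounded-error continuous-time and discrete query complexities agree up to a constant factor [25]. Hence $\mathrm Q=O(r)$. ∎

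**Discussion.** A version of Theorem 1 holds for the Laplacian Hamiltonian of [1]. Take two copies of $G$. For each vertex $v$, add $d+1-\deg v$ new vertices, each adjacent to the two copies of $v$. On states that are antisymmetric under exchange of the copies, the Laplacian acts as $d+1-H$. A walk started at one copy of $\mathrm{in}$ has half its weight in this subspace. At time $T$, it is therefore at one of the two copies of $\mathrm{out}$ with probability at least $(1-\epsilon)/2$. The new graph has at most $(d+3)N$ vertices, and a query to it can be simulated with one query to $G$, so the classical cost remains linear.

The classical bound in Theorem 1 is optimal up to its constant, but we do not claim that the quantum time is. Our $T$ is a large fixed power of $\log N$, whereas welded trees can be crossed with $O(\log N)$ quantum queries [5]. The construction also relies on existence theorems for its fixed matrices, although the walk in Theorem 1 needs no knowledge of them. Two questions remain: whether $T=O(\log N)$ is compatible with a linear classical cost, and whether the factor $\log\log N$ in Theorem 6 can be removed.

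---

**References**

[1] A. M. Childs, E. Farhi, and S. Gutmann, *An example of the difference between quantum and classical random walks*, quant-ph/0103020.

[2] A. M. Childs, R. Cleve, E. Deotto, E. Farhi, S. Gutmann, and D. A. Spielman, *Exponential algorithmic speedup by a quantum walk*, STOC 2003.

[3] S. A. Fenner and Y. Zhang, *A note on the classical lower bound for a quantum walk algorithm*, quant-ph/0312230.

[4] Y. Atia and S. Chakraborty, *Improved upper bounds for the hitting times of quantum walks*, arXiv:2005.04062.

[5] S. Jeffery and S. Zur, *Multidimensional quantum walks*, STOC 2023.

[6] G. Li, L. Li, and J. Luo, *Recovering the original simplicity: succinct and deterministic quantum algorithm for the welded tree problem*, arXiv:2304.08395.

[7] S. Balasubramanian, T. Li, and A. Harrow, *Exponential speedups for quantum walks in random hierarchical graphs*, arXiv:2307.15062.

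[8] J. Carolan, A. M. Childs, M. Coudron, A. S. Gilani, D. Miloschewsky, and S. Podder, *Algorithmic wave-particle duality: pathfinding in welded trees is hard*, arXiv:2611.05912.

[9] S. Aaronson and A. Ambainis, *Forrelation: a problem that optimally separates quantum from classical computing*, arXiv:1411.5729.

[10] N. Bansal and M. Sinha, *$k$-Forrelation optimally separates quantum and classical query complexity*, arXiv:2008.07003.

[11] A. A. Sherstov, A. A. Storozhenko, and P. Wu, *An optimal separation of randomized and quantum query complexity*, STOC 2021.

[12] Z. Ye, *Separations between randomized and exact quantum query complexity for Boolean functions*, arXiv:2611.21189.

[13] D. W. Berry, A. M. Childs, and R. Kothari, *Hamiltonian simulation with nearly optimal dependence on all parameters*, FOCS 2015.

[14] B. S. Kashin, *Diameters of some finite-dimensional sets and classes of smooth functions*, Izv. Akad. Nauk SSSR Ser. Mat. **41**, 334 (1977).

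[15] A. W. Marcus, D. A. Spielman, and N. Srivastava, *Interlacing families IV: bipartite Ramanujan graphs of all sizes*, FOCS 2015.

[16] M. Rudelson and R. Vershynin, *On sparse reconstruction from Fourier and Gaussian measurements*, Comm. Pure Appl. Math. **61**, 1025 (2008).

[17] E. Farhi, J. Goldstone, and S. Gutmann, *A quantum algorithm for the Hamiltonian NAND tree*, Theory Comput. **4**, 169 (2008); B. W. Reichardt, *Span programs and quantum query complexity*, arXiv:0904.2759.

[18] A. Wójcik et al., *Unmodulated spin chains as universal quantum wires*, Phys. Rev. A **72**, 034303 (2005).

[19] V. Guruswami, J. R. Lee, and A. Razborov, *Almost Euclidean subspaces of $\ell_1^N$ via expander codes*, Combinatorica **30**, 47 (2010).

[20] R. I. Oliveira, Ann. Appl. Probab. **19**, 1200 (2009); N. S. Pillai and A. Smith, Ann. Appl. Probab. **27**, 631 (2017).

[21] C. Lu, M. Qin, F. Song, P. Yao, and M. Zhao, *Quantum pseudorandom scramblers*, arXiv:2309.08941; L. Shou and A. V. Gorshkov, *Log-depth entanglement transition in hypercube Gaussian boson sampling*, arXiv:2609.12043.

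[22] R. O'Donnell, *Analysis of Boolean Functions* (Cambridge University Press, 2014), Chapter 9.

[23] J. Patarin, *The "coefficients H" technique*, SAC 2008.

[24] L. H. Ozarow and A. D. Wyner, *Wire-tap channel II*, AT&T Bell Lab. Tech. J. **63**, 2135 (1984).

[25] T. Lee, R. Mittal, B. W. Reichardt, R. Špalek, and M. Szegedy, *Quantum query complexity of state conversion*, FOCS 2011.
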